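# The gonality of very general Jacobians and abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose a family of $g$-dimensional abelian varieties has Zariski dense symplectic monodromy and its very general member contains a curve of gonality $k$. We prove that the family has at most $2g+2k-5$ moduli. This bound is sharp. It shows that a very general Jacobian has covering gonality exactly $\lfloor (g+3)/2\rfloor$, answering a question of Bastianelli and Picco. For a very general abelian variety we prove the lower bound $g^2/2-2g^{3/2}$, where only linear bounds were known. We also prove a conjecture of Voisin on powers of divisors.

## 1. Introduction

Varieties are irreducible and complex, and Chow groups have rational coefficients. For an abelian variety $A$, let $\operatorname{gon}(A)$ be the least gonality of a smooth projective curve with a nonconstant map to $A$. Since curves can be translated, this is also the covering gonality of $A$.

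An *orbit of degree $k$* is a fibre of the map
$$A^k\to CH_0(A),\qquad (a_1,\dots,a_k)\mapsto \{a_1\}+\dots+\{a_k\}.$$
An orbit is a countable union of closed subsets, so it is either countable or contains a curve. In the second case it is called *positive-dimensional*. A curve of gonality $k$ in $A$ gives a positive-dimensional orbit of degree $k$.

### Previous results

**Very general abelian varieties of dimension $g$.** Pirola [20] proved $\operatorname{gon}(A)\ge3$ for $g\ge3$, and Alzati–Pirola [2] proved $\operatorname{gon}(A)\ge4$ for $g\ge4$. The problem of the growth in $g$ was posed in [7]. Voisin [23] obtained a logarithmic lower bound. Martin [17] proved $\operatorname{gon}(A)>k$ when $g\ge 2k-2$ and $k\ge3$; the bound $\lceil 2g/3\rceil+1$ has also been credited to him. Voisin [23] suggested that the orbit of $k\{0\}$ should be countable once $g$ exceeds a constant times $\sqrt k$.

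For the degree of irrationality, the best lower bound is $(3g+1)/2$ [12]. For the geometric genus of a curve in $A$, it is Pirola's $g(g-1)/2+1$ [21].

**Very general Jacobians.** The equality $\operatorname{gon}(JC)=\operatorname{gon}(C)$ was known for $g\le4$. Bastianelli and Picco [8, §3] asked whether it holds for $g\ge5$. The covering gonality of the symmetric product $C^{(m)}$ was computed for $m\le4$ in [6, 8]. The case $m\ge5$ is listed as an open problem in [11].

**Powers of divisors.** Voisin [24] proved that $L\in\operatorname{Pic}^0(A)$ with $L^2=0$ is torsion, if $A$ is very general of dimension at least $4$ or a very general Jacobian of genus $4$. She expected the same for Jacobians of every genus $g\ge4$. She also conjectured that $L^u=0$ forces $L$ to be torsion when $A$ is very general of dimension $g\ge2u$.

### New results

Let $\mathcal A\to S$ be a polarized abelian scheme of relative dimension $g\ge2$ over a smooth quasi-projective variety. Call it a *full family* if its moduli map is quasi-finite and its monodromy is Zariski dense in $\mathrm{Sp}_{2g}$. Put
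$$d=\dim S,\qquad d_u=d-gu+\binom u2\quad(1\le u\le g).$$
The universal family of any polarization type, with a level structure, is full. It has $d_u=\binom{g-u+1}{2}$.

**Theorem A.** *If a very general member of a full family has a positive-dimensional orbit of degree $k$, then*
$$d\le 2g+2k-5 .$$

For $2\le k\le (g+2)/2$, Jacobians of $k$-gonal curves give equality. The case $k=2$ is due to Naranjo–Pirola [19]; see also [13].

**Corollary B.** *Let $2\le e\le\lfloor (g+3)/2\rfloor$, and let $C$ be a very general curve of genus $g\ge 2$ and gonality $e$. Then $\operatorname{gon}(JC)=e$, and $C^{(m)}$ has covering gonality $e$ for all $1\le m\le g$. In particular, a very general curve of genus $g$ satisfies*
$$\operatorname{gon}(JC)=\left\lfloor \frac{g+3}{2}\right\rfloor .$$

**Theorem C.** *Let $A$ be a very general abelian variety of dimension $g\ge2$, of any polarization type. If $A$ has a positive-dimensional orbit of degree $k$, then*
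$$k\ \ge\ \max\left\{\frac{g^2-3g+10}{4},\ \ \frac{g^2}{2}-2g^{3/2}\right\}.$$

The same bound therefore holds for $\operatorname{gon}(A)$ and for the degree of irrationality. It exceeds the earlier gonality bounds for every $g\ge6$. It shows that *all* orbits of degree $k$ are countable when $g\ge2\sqrt k+2$, which confirms Voisin's suggestion.

A curve of genus $\gamma$ has gonality at most $(\gamma+3)/2$. So every curve in $A$ has geometric genus at least $g^2-4g^{3/2}-3$, asymptotically twice Pirola's bound. We do not claim that Theorem C is sharp.

**Theorem D.** *Let $A$ be a very general member of a full family, and let $1\le u\le g$.*

1. *Let $a_1,\dots,a_k\in A$ generate a group of rank $r$ with $ru\le d_u$. If $\sum n_i\{a_i\}=0$ in $CH_0(A)$, then $\sum n_i\,a_i^{\otimes u}=0$ in $(A\otimes\mathbb Q)^{\otimes u}$.*
2. *If $u\le d_u$, every $L\in \operatorname{Pic}^0(A)$ with $L^u=0$ in $CH^u(A)$ is torsion.*

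For the universal family, part 2 applies when $g\ge2u$, which proves Voisin's conjecture. It also applies when $g\ge u+\sqrt{2u}$. For very general Jacobians $d_2=g-2$, so it applies to $u=2$ in every genus $g\ge4$.

### Method

We use invariants of spread cycles, as in Kerr–Lewis [16, §§4, 7]. To detect a cycle in the Abel–Jacobi kernel, one spreads it out, restricts the spread to subvarieties of the base, and takes higher invariants there. For a constant family, their reduced higher cycle class wedges the current of the spread with a fixed test form and pushes the result to the base. For zero-cycles this construction goes back to Mumford [18].

A full family has no fixed test forms. We therefore restrict to the leaves, usually transcendental, along which $u$ chosen holomorphic one-forms have constant periods. These leaves replace the loci of nonsimple abelian varieties used in [17, 20, 23].

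We then show that abelian logarithms vary on these leaves as independently as dimensions allow. This uses Ax's method [5], in the form given by Blázquez-Sanz, Casale, Freitag and Nagloo [9]. Related arguments compute the rank of the Betti map [4, 14]. Voisin [24], with an argument of Baldi, also combines [9] with infinitesimal invariants.

## 2. The invariant of a spread zero-cycle

### Spreading out

Fix a full family. It is defined over the algebraic closure $k_0\subset\mathbb C$ of a finitely generated field. Let $s\in S(\mathbb C)$ lie over the generic point of the $k_0$-model, as a very general point does. Put $A=\mathcal A_s$.

Let $K\subset\mathbb C$ be a finitely generated extension of $k_0(S)$. Choose a smooth quasi-projective $k_0$-variety with function field $K$, and let $X$ be its complexification. We shrink $X$ freely. There is a dominant morphism $X\to S$. Finitely many points $a_i\in A(K)$ extend to sections $x_i$ of $\mathcal A_X\to X$, which satisfy the same integral linear relations as the $a_i$.

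With rational coefficients, $CH_0(A_K)\to CH_0(A)$ is injective. Hence, if $\sum n_i\{a_i\}=0$, we may assume
$$\sum n_i\,[x_i(X)]=0\quad\text{in }CH^g(\mathcal A_X).\tag{1}$$

### Forms with constant periods

Fix $1\le u\le g$. Let $P_S\to S$ parametrize $u$-tuples $(\omega_1,\dots,\omega_u)$ of linearly independent holomorphic one-forms on a fibre. Then $\dim P_S=d+gu$. Put $P=X\times_SP_S$. Using the Gauss–Manin connection, define
$$T_p=\{\xi\in T_pP:\ \nabla_\xi\,\omega_1=\dots=\nabla_\xi\,\omega_u=0\}.$$
This is the common kernel of the differentials of all periods of the $\omega_j$. We restrict to the dense Zariski open subset of $P$ where its dimension is minimal.

For a section $x$ of $\mathcal A_X$, set
$$\eta_j(x)=d\Big(\int_0^x\omega_j\Big)\Big|_{T_p}\in T_p^* .$$
Changing the path adds a period, so $\eta_j(x)$ is well defined. It is additive in $x$, and so extends $\mathbb Q$-linearly to $\mathcal A(X)\otimes\mathbb Q$.

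**Lemma 1.** *If (1) holds, then*
$$\sum_i n_i\ \eta_1(x_i)\wedge\dots\wedge\eta_u(x_i)=0\quad\text{in }\textstyle\bigwedge^uT_p^* .$$

*Proof.* Work over a small ball $\Delta\subset P$ around $p$. Choose periods of the $\omega_j$ whose differentials form a basis of the annihilator of $T$ on $\Delta$. Let $\nu$ be the wedge product of these differentials.

Each $\omega_j$ defines a fibrewise linear function $\ell_j$ on the Lie algebra bundle of $\pi:\mathcal A_\Delta\to\Delta$. Translation by a lattice section adds a period to $\ell_j$. The differential of any period has zero wedge product with $\nu$. Hence
$$\Theta=\nu\wedge d\ell_1\wedge\dots\wedge d\ell_u$$
descends to a holomorphic form on $\mathcal A_\Delta$. Let $m$ be its degree.

Let $\delta_{\mathfrak Z}$ be the integration current of the pullback of the cycle (1) to $\mathcal A_P$. This cycle is a rational combination of divisors of functions on subvarieties. The Poincaré–Lelong formula therefore gives $\delta_{\mathfrak Z}=\bar\partial R$ for a current $R$ of bidegree $(g,g-1)$. Over $\Delta$,
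$$\sum n_i\,x_i^*\Theta=\pi_*(\delta_{\mathfrak Z}\wedge\Theta)=\bar\partial\,\pi_*(R\wedge\Theta)=0,$$
because $\pi_*(R\wedge\Theta)$ has bidegree $(m,-1)$.

Finally, $x_i^*\Theta=\nu\wedge\bigwedge_jd\int_0^{x_i}\omega_j$. A form whose wedge product with $\nu$ is zero restricts to zero on $T_p$. ∎

Call an algebraic vector field $v$ on $X$ *vertical* if it maps to zero in $TS$. The abelian variety is constant in the direction of $v$. So a section $x$ has a derivative $vx$, which is a section of the Lie algebra bundle. Lift $v$ to $P=X\times_SP_S$ by keeping the point of $P_S$ fixed. Then
$$v\in T_p,\qquad \eta_j(x)(v)=\omega_j(vx).\tag{2}$$

## 3. The independence theorem

**Proposition 2.** *Let $x_1,\dots,x_n$ be $\mathbb Z$-linearly independent sections of $\mathcal A_X$. Assume one of the following.*

* *(a) $nu\le d_u$.*
* *(b) $nu\le d_u+1$, and $vx_i\not\equiv0$ for some $i$ and some vertical vector field $v$.*

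*Then the $nu$ covectors $\eta_j(x_i)\in T_p^*$ are linearly independent over $\mathbb C$ for all $p$ in a dense Zariski open subset of $P$.*

We use two published results.

* **Bonnet [10].** For an algebraic foliation on a variety $P$, there is a dominant rational map $\varphi:P\dashrightarrow B$ with the following property. For very general $p$, the leaf through $p$ and the fibre of $\varphi$ through $p$ have the same Zariski closure.
* **Verdier [22].** A dominant morphism of varieties is a topological fibre bundle over a dense Zariski open subset of the target.

We also use a standard consequence of the second result. A dominant morphism of smooth varieties induces a map of fundamental groups whose image has finite index. So Zariski density of monodromy in a connected group is preserved by dominant base change.

### The period map

Shrink $X$ so that $0,x_1,\dots,x_n$ are disjoint, and let $\Sigma$ be their union. The relative de Rham cohomology
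$$\mathcal E=\mathcal H^1_{dR}\big((\mathcal A_X,\Sigma)/X\big)$$
is an algebraic vector bundle with an algebraic flat connection $\nabla$. Its fibre $E$ at a base point fits into an exact sequence
$$0\to\mathbb C^n\to E\to H\to0,$$
where $H$ is the first cohomology of the abelian variety.

Let $G\subset \mathrm{GL}(E)$ consist of the automorphisms that fix $\mathbb C^n$ pointwise and are symplectic on $H$. It contains the monodromy, and
$$G\cong \mathrm{Sp}(H)\ltimes N,\qquad N=\operatorname{Hom}(H,\mathbb C^n).$$
Write $\mathfrak g$ and $\mathfrak n$ for the Lie algebras. Then
$$\text{every proper ideal of }\mathfrak g\text{ is contained in }\mathfrak n.\tag{3}$$
Indeed, an ideal not contained in $\mathfrak n$ surjects onto the simple algebra $\mathfrak{sp}(H)$. It therefore contains $\mathfrak{sp}(H)\cdot\mathfrak n=\mathfrak n$.

A holomorphic one-form defines a class in relative cohomology. So the $\omega_j$ give algebraic sections $\tilde\omega_j$ of the pullback of $\mathcal E$ to $P$. In a local flat trivialization, they define a holomorphic map
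$$\Phi=(\tilde\omega_1,\dots,\tilde\omega_u)$$
with values in
$$Y=\{(y_1,\dots,y_u)\in E^u:\ \text{the images in }H\text{ are independent and pairwise orthogonal}\}.$$
The coordinates of $\Phi$ are the periods of the $\omega_j$ and the integrals $\int_0^{x_i}\omega_j$.

By Witt's theorem, $\mathrm{Sp}(H)$ is transitive on isotropic $u$-frames in $H$. The group $N$ is transitive on the lifts of a given frame. Thus $G$ is transitive on $Y$, and
$$\dim Y=2gu-\binom u2+nu.\tag{4}$$
Although $\Phi$ is transcendental and only locally defined, its differential is the algebraic bundle map $(\nabla\tilde\omega_j)_j:TP\to\mathcal E^{\oplus u}$.

The next lemma is classical; compare [3].

**Lemma 3.** *The monodromy of $\mathcal E$ is Zariski dense in $G$.*

*Proof.* Its Zariski closure $M$ is defined over $\mathbb Q$ and surjects onto $\mathrm{Sp}(H)$. Hence $M\cap N$ is a rational $\mathrm{Sp}(H)$-submodule of $N$. It equals $\operatorname{Hom}(H,J)$ for a rational subspace $J\subset\mathbb C^n$.

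Suppose $J\ne\mathbb C^n$, and choose a nonzero $m\in\mathbb Z^n$ annihilating $J$. Consider the relative homology classes whose boundary is a multiple of $\sum m_i(\{x_i\}-\{0\})$. They form a rational representation of $M$ on which $M\cap N$ acts trivially. This representation is therefore completely reducible. After replacing $m$ by a multiple, we get a monodromy-invariant integral class with boundary $\sum m_i(\{x_i\}-\{0\})$.

Integration over this class gives a single-valued holomorphic logarithm $\lambda$ of $x=\sum m_ix_i$. For every integer $t\geq1$, $\exp(\lambda/t)$ is a section of the finite étale cover $[t]^{-1}(x)\to X$, so it is algebraic. Thus $x$ is infinitely divisible in $\mathcal A(\mathbb C(X))$.

The family has no fixed part, so this group is finitely generated by the Lang–Néron theorem [15]. Hence $x=0$, contradicting the independence of the $x_i$. ∎

The following is the form of Ax–Schanuel that we need. Its proof follows [9].

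**Lemma 4.** *Let $W\subset P$ be a smooth locally closed subvariety on which the monodromy of $\mathcal E$ is Zariski dense in $G$. Let $\mathcal L\subset W$ be a connected complex submanifold that is Zariski dense in $W$. If a branch of $\Phi$ is defined and constant on $\mathcal L$, then $d\Phi$ surjects onto the tangent space of $Y$ at some point of $\mathcal L$.*

*Proof.* Let $\rho:Q\to W$ be the algebraic principal $G$-bundle of isomorphisms $q:E\to\mathcal E_w$ that fix $\mathbb C^n$ and respect the symplectic forms. It carries the algebraic $\mathfrak g$-valued one-form $\Omega=q^{-1}\nabla q$. In the flat trivialization defining $\Phi$, the isomorphism $q$ becomes a holomorphic map $f$ to $G$, and $\Omega=f^{-1}df$.

Lift $\mathcal L$ to $\hat{\mathcal L}\subset Q$ by the condition $f=1$. Let $\hat W$ be the Zariski closure of $\hat{\mathcal L}$. It is irreducible and dominates $W$. By the identity theorem, every nonempty open subset of $\hat{\mathcal L}$ is Zariski dense in $\hat W$.

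Let $y$ be the value of $\Phi$ on $\mathcal L$. The algebraic equations $q(y_j)=\tilde\omega_j$ hold on $\hat{\mathcal L}$, hence on $\hat W$. Therefore
$$\Phi\circ\rho=f\cdot y\quad\text{on }\hat W\text{ near }\hat{\mathcal L}.\tag{5}$$

Let $\hat W^\circ$ be the Zariski open set where $\hat W$ is smooth and $\Omega|_{T\hat W}$ has maximal rank. Choose $q_0\in\hat{\mathcal L}\cap\hat W^\circ$. By the constant rank theorem, $f$ maps a neighbourhood of $q_0$ in $\hat W$ submersively onto a submanifold of $G$ through $1$. Let $\mathfrak h\subset\mathfrak g$ be the tangent space of this submanifold at $1$.

Since $f=1$ on $\hat{\mathcal L}$, we have $\Omega(T_q\hat W)=\mathfrak h$ for all $q\in\hat{\mathcal L}$ near $q_0$. The map $q\mapsto\Omega(T_q\hat W)$ is a morphism from $\hat W^\circ$ to a Grassmannian. By Zariski density it is constant, with value $\mathfrak h$.

The Maurer–Cartan equation $d\Omega(\xi,\xi')=-[\Omega\xi,\Omega\xi']$ now shows that $\mathfrak h$ is a Lie subalgebra. Let $G_{\mathfrak h}$ be the corresponding connected Lie subgroup, which need not be closed.

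Along a loop in $\hat W^\circ$ based at $q_0$, the continuation of $f$ solves $df=f\Omega$ with initial value $1$. It therefore stays in $G_{\mathfrak h}$. So the monodromy of $\mathcal E$ on $\hat W^\circ$ lies in $G_{\mathfrak h}$. Since $\hat W^\circ$ dominates $W$, this monodromy is Zariski dense in $G$.

The normalizer of $\mathfrak h$ is algebraic and contains $G_{\mathfrak h}$, so $\mathfrak h$ is an ideal. Density also gives $\mathfrak h\not\subset\mathfrak n$. By (3), $\mathfrak h=\mathfrak g$. Thus $f|_{\hat W}$ is a submersion at $q_0$. Since $G$ is transitive on $Y$, equation (5) shows that $d\Phi$ is surjective at $\rho(q_0)$. ∎

### Proof of Proposition 2

It suffices to show that $d\Phi$ surjects onto the tangent space of $Y$ at one point. It is then surjective on a dense Zariski open set. That tangent space contains $(\mathbb C^n)^u$, whose inverse image is exactly $T_p$. The resulting surjection $T_p\to(\mathbb C^n)^u$ has coordinates $\eta_j(x_i)$, so these covectors are independent.

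Shrink $P$ so that $d\Phi$ has constant rank and $P\to P_S$ is smooth. In case (b), also arrange that $\omega_1(vx_i)$ vanishes nowhere. Then $\ker d\Phi$ is an algebraic foliation.

Apply Bonnet's theorem to it. After further shrinking, $\varphi:P\to B$ is smooth and a topological fibre bundle. Take a very general $p$. Let $W$ be the fibre through $p$, and let $\mathcal L$ be a small piece of the leaf through $p$. Then $\mathcal L$ is Zariski dense in $W$.

The image of $\pi_1(W)$ is normal in $\pi_1(P)$. By Lemma 3, the Zariski closure of the monodromy on $W$ is therefore normal in $G$. If it equals $G$, Lemma 4 finishes the proof.

Otherwise, (3) shows that the monodromy of $W$ on $H$ is finite. On a connected finite étale cover of $W$, the period map to Siegel space is then single-valued. It is constant, because Siegel space is biholomorphic to a bounded domain. The moduli map of $S$ is quasi-finite, so $W$ maps to a point of $S$.

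Along $\mathcal L$, the $\omega_j$ are thus forms with constant periods on a fixed abelian variety, so they are constant. Hence
$$\ker d\Phi_p\subset\ker\big(T_pP\to TP_S\big).$$
The right side has codimension $d+gu$ in $T_pP$. In case (b) the inclusion is strict, because by (2) the vector $v$ lies in the right side but not in the left.

Put $\epsilon=0$ in case (a) and $\epsilon=1$ in case (b). By (4),
$$\operatorname{rank}d\Phi_p\ \ge\ d+gu+\epsilon\ =\ 2gu-\binom u2+d_u+\epsilon\ \ge\ \dim Y .$$
So $d\Phi_p$ is surjective in this case too. ∎

## 4. Proofs of the theorems

### The relation attached to an orbit

Let $\Gamma\subset A^k$ be an irreducible curve contained in an orbit. Choose a finitely generated extension $K'\subset\mathbb C$ of $k_0(S)$ over which $\Gamma$ and a point $b\in\Gamma$ are defined. Choose $a\in\Gamma(\mathbb C)$ generic over $K'$, and put $K=K'(a)$.

Spreading out gives $X\to X'\to S$, with $X\to X'$ smooth of relative dimension one. The coordinates of $a$ give sections $x_1,\dots,x_k$. The coordinates of $b$ give sections $x_1',\dots,x_k'$ pulled back from $X'$.

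Let $v$ be a nonzero vector field tangent to the fibres of $X\to X'$. Then $vx_i'=0$ for all $i$. Moreover, $vx_i\not\equiv0$ exactly when the $i$th coordinate is nonconstant on $\Gamma$.

Apply Lemma 1 to $\sum\{a_i\}-\sum\{b_i\}=0$ and contract with $v$. By (2), the terms from the $x_i'$ disappear. We obtain, for every $u$,
$$\iota_v\sum_{i=1}^k\eta_1(x_i)\wedge\dots\wedge\eta_u(x_i)=0.\tag{6}$$

Let $V$ be the span of $x_1,\dots,x_k$ in $\mathcal A(X)\otimes\mathbb Q$, and let $r=\dim V$.

**Lemma 5.** *We have $2r\ge d_2+2=d-2g+3$.*

*Proof.* Suppose $2r\le d_2+1$, and take $u=2$. Renumber so that $x_1,\dots,x_r$ is a basis of $V$. Since $\Gamma$ is a curve, $vx_l\not\equiv0$ for some $l\le r$. By Proposition 2(b), the $2r$ covectors $\eta_1(x_l),\eta_2(x_l)$ with $l\le r$ are independent at a general point.

Write $x_i=\sum_{l\le r}c_{il}x_l$ with $c_{il}\in\mathbb Q$. The matrix $\beta_{lm}=\sum_ic_{il}c_{im}$ is positive definite, hence invertible. Equation (6) becomes
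$$\iota_v\sum_{l,m\le r}\beta_{lm}\ \eta_1(x_l)\wedge\eta_2(x_m)=0 .$$
The coefficient of $\eta_2(x_m)$ gives $\sum_l\beta_{lm}\,\omega_1(vx_l)=0$ for every $m$. Thus $\omega_1(vx_l)=0$ for all $l\le r$. This is impossible for general $\omega_1$. ∎

### Proof of Theorem A

By the Albanese map, the sum $a_1+\dots+a_k$ is constant modulo torsion on $\Gamma$. Since $\Gamma$ is irreducible, the sum is constant. Translate all coordinates by the same point so that it is zero.

Then $\sum x_i=0$, so $r\le k-1$. Lemma 5 gives $d\le 2g+2r-3\le2g+2k-5$. ∎

### Proof of Corollary B

The curves of gonality at most $e$ form an irreducible closed subvariety of $M_g$. It contains the hyperelliptic locus and has dimension $\min\{2g+2e-5,\ 3g-3\}$. Pass to a smooth, generically finite, surjective cover carrying a family of curves.

The hyperelliptic family has Zariski dense monodromy [1]. So some Jacobian in our family has Mumford–Tate group $\mathrm{GSp}_{2g}$, and then the very general one does too. The connected algebraic monodromy group is normal in the derived generic Mumford–Tate group [3]. It is nontrivial because the family is not isotrivial. Hence it equals $\mathrm{Sp}_{2g}$.

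By Torelli's theorem, the Jacobians form a full family after shrinking the base. Theorem A, with $k=\operatorname{gon}(JC)$, gives
$$k\ge\min\Big\{e,\ \Big\lceil\frac{g+2}2\Big\rceil\Big\}=e .$$
The curve $C\subset JC$ gives the opposite inequality.

For $m\le g$, the Abel–Jacobi map $C^{(m)}\to JC$ is birational onto its image. So it contracts no curve through a general point, and every such curve has gonality at least $e$. The curves $C+p_1+\dots+p_{m-1}$ cover $C^{(m)}$ and have gonality $e$. ∎

### Proof of Theorem C

The first bound is Theorem A with $d=g(g+1)/2$. The second uses invariants of higher degree.

**Proposition 6.** *Let $3\le u\le g$, and suppose $n=\lfloor(d_u+1)/u\rfloor\ge2$. If a very general member of the full family has a positive-dimensional orbit of degree $k$, then*
$$k\ge(u-2)(n-1)+3 .$$

*Proof.* Suppose $k\le(u-2)(n-1)+2$. Delete the coordinates that are constant on $\Gamma$. This can only decrease $k$, so we may assume $vx_i\not\equiv0$ for all $i$.

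Since $d_u\le d_2$, Lemma 5 gives
$$2r\ge d_u+2>nu>k .$$
Renumber so that $x_1,\dots,x_r$ is a basis of $V$. There are only $k-r<r$ other sections, so their span misses one of the basis elements, say $x_1$. Thus $x_1$ lies neither in the span of $x_2,\dots,x_r$ nor in the span of $x_{r+1},\dots,x_k$.

Divide $\{2,\dots,r\}$ and $\{r+1,\dots,k\}$ separately into blocks of size at most $n-1$. The number of blocks needed is
$$\Big\lceil\frac{r-1}{n-1}\Big\rceil+\Big\lceil\frac{k-r}{n-1}\Big\rceil\ \le\ \frac{k-1+2(n-2)}{n-1}\ <\ u .$$
Label the blocks $I_2,\dots,I_u$, allowing empty ones.

For each $l$, choose a maximal independent subset of $\{x_i:i\in I_l\}$ and add $x_1$ to it. This gives at most $n$ independent sections. By Proposition 2(b), at a general $p$ there are vectors $\xi_2,\dots,\xi_u\in T_p$ such that, for all $j$,
$$\eta_j(x_i)(\xi_l)=0\quad(i\in I_l),\qquad \eta_j(x_1)(\xi_l)=\delta_{jl}.$$

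Evaluate (6) on $\xi_2,\dots,\xi_u$. Every term with $i\ne1$ vanishes, because $i$ lies in some $I_l$. The term with $i=1$ equals $\omega_1(vx_1)$, which is nonzero at a general point. This is a contradiction. ∎

The second bound of Theorem C is trivial for $g\le16$. For $g>16$, put $h=\sqrt g$ and $u=\lceil h\rceil$. Then $h\le u<h+1$, and
$$d_u=\binom{g-u+1}2\ge\frac{(h^2-h)(h^2-h-1)}2\ge\frac{h^3(h-2)}2\ge2u .$$
So $n\ge2$ and $n-1\ge d_u/u-2$. Proposition 6 gives
$$k\ \ge\ \Big(1-\frac2u\Big)d_u-2u+7\ \ge\ \frac{h^2(h-2)^2}2-2h+5\ \ge\ \frac{g^2}2-2g^{3/2}.\qquad∎$$

### Proof of Theorem D

For part 1, spread the $a_i$ to sections $x_i$. Their rational span $V$ is identified with the span of the $a_i$ in $A\otimes\mathbb Q$. Apply Proposition 2(a) to a basis of $V$ chosen among the $x_i$. At a general $p$, it shows that the map
$$V^{\otimes u}\to\textstyle\bigwedge^uT_p^*,\qquad z_1\otimes\dots\otimes z_u\mapsto\eta_1(z_1)\wedge\dots\wedge\eta_u(z_u)$$
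is injective. By Lemma 1, this map kills $\sum n_ix_i^{\otimes u}$. So that tensor is zero.

For part 2, write $L=\theta_a-\theta$, where $\theta$ is an ample divisor and $\theta_a$ is its translate by $a\in A$. By [23, Introduction], which uses Beauville's Fourier transform, $L^u=0$ is equivalent to the vanishing of the Pontryagin power
$$(\{a\}-\{0\})^{*u}=\sum_{j=0}^u(-1)^{u-j}\binom uj\{ja\}.$$
These points generate a group of rank at most one, so part 1 applies and gives
$$0=\sum_{j=0}^u(-1)^{u-j}\binom uj j^u\,a^{\otimes u}=u!\,a^{\otimes u}.$$
Hence $a$ is torsion, and so is $L$. ∎
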